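\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\HH{{\mathcal H}^1}
\def\YY{{\mathcal Y}}
\def\QQ{{\mathcal Q}}
\def\eps{\varepsilon}
\def\dist{{\rm dist}}
\def\Per{{\rm Per}}
\def\mm{{\rm m}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp-interface limit of planar multiwell energies]{On the sharp-interface limit of planar multiwell energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\Gamma$-limit of the second-gradient model of solid-solid phase transitions in the plane for any finite number of wells, with or without frame indifference, on any bounded Lipschitz domain. Nothing is assumed about the relative position of the wells, so that interfaces may meet, split or accumulate. The limit is an integral over the jump set of the deformation gradient, and its density is a limit of local Dirichlet problems. Earlier $\Gamma$-convergence theorems for this model concern two wells, with restrictions on the domain or on the potential.
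\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^2$ be a bounded Lipschitz domain and let $W$ be a stored energy function which is comparable to the squared distance from a finite union of wells $K=SO(2)U_1\cup\dots\cup SO(2)U_N$. We also allow $K$ to be a finite set of $m\times2$ matrices (see \S 2.1). The subject of this paper is the limit as $\eps\to0$ of
$$
E_\eps(u;\Omega):=\int_\Omega e_\eps(u)\,dx\quad\hbox{with}\quad e_\eps(u):={1\over\eps}W(\nabla u)+\eps|\nabla^2u|^2.
$$
This is the standard diffuse-interface model for martensitic transformations, in which each well describes a phase or a variant (see \cite{BJ,Bh}). The problem is to decide whether $E_\eps$ has a $\Gamma$-limit, and whether this limit is an integral over the interfaces.

For two wells without frame indifference, the problem was solved by Conti, Fonseca and Leoni \cite{CFL} under additional structural hypotheses on $W$ (see also \cite{De} for a different hypothesis in the plane, and \cite{DDFS} for space-dependent wells). Conti and Schweizer \cite{CS1,CS2} treated two frame-indifferent wells on strictly star-shaped planar domains. Davoli and Friedrich \cite{DF} treated two wells with a single rank-one connection in any dimension, after adding an anisotropic penalization. All these works use the fact that limits are locally laminates (see \cite{DM}). Each interface then runs from boundary to boundary, and an optimal transition layer can be laid along its whole length.

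This fails for more wells. Interfaces meet at junctions, as in crossing twins \cite{Bh}, and there can be arbitrarily small stress-free inclusions \cite{CKZ}. Rigidity estimates are known under conditions on the wells \cite{CC,JL}, and compactness was proved for a discrete multiwell model in \cite{KLLR}. For general singular perturbations, Poliakovsky \cite{Po1,Po2} obtained an upper bound from periodic profiles and a lower bound from unconstrained ones. To our knowledge it has remained open whether these two bounds agree for multiwell energies, and whether the $\Gamma$-limit exists.

We answer both questions in the plane. First, we prove that the least energy $k_0(\ell)$ needed to approximate a flat interface $\ell$ by arbitrary sequences equals a constant $k(\ell)$ defined by local Dirichlet problems (Theorem \ref{T1}). Second, we deduce that $E_\eps(\cdot;\Omega)$ $\Gamma$-converges to
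$$
E_0(v;\Omega)=\int_{S_v}k(\ell_x)\,d\HH(x)\quad\hbox{for }\nabla v\in BV(\Omega;K),
$$
where $S_v$ is the jump set of $\nabla v$ and $\ell_x$ is the blow-up of $v$ at $x$ (Theorem \ref{T2}). The proof is two-dimensional, and we make no claim in higher dimensions.

The guiding idea is taken from the relaxation theorem of Anza Hafsa and Mandallena \cite{AM}, which builds on the global method of \cite{BFM}. There, an energy density is identified by comparing the energy with sums of local Dirichlet minima over disjoint small sets, boundary values being adjusted by De Giorgi's slicing. In our problem slicing alone is not enough, because cut-off errors are multiplied by $1/\eps$: cutting across a layer of thickness $s$ costs about $s^2/\eps$, and $s$ may be far larger than $\sqrt\eps$. We therefore choose the sets by a stopping time adapted to the thickness, and we let each local Dirichlet problem have its own parameter $t\geq\eps$. Passing from $\eps$ to $t$ loses the factor $\Theta:=\max_\ell k(\ell)/k_0(\ell)$. For a suitable interface realizing this maximum, all the resulting inequalities are almost equalities. If $\Theta>1$, this forces the layer to be thinner than the stopping rule allows. To perform the cuts we adapt the $H^{1/2}$-rigidity on lines introduced in \cite{CS1,CS2}.

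The results are stated in Section 2. Section 3 contains the compactness and rigidity estimates. In \S 4.1 we prove a lower bound with $k_0$ and an upper bound with $k$, along known lines. The cut is carried out in \S 4.2 and the change of parameter in \S 4.3. They are combined in \S 4.4 to prove Theorem \ref{T1}, from which Theorem \ref{T2} follows in \S 4.5.

\subsubsection*{Notation}
\begin{itemize}
\item $B_\rho(x)$ is the open ball with center $x$ and radius $\rho$, and $A(\rho):=\{x:\dist(x,A)<\rho\}$.
\item $Q^\nu$ is the open unit square centered at $0$ with two sides orthogonal to $\nu$. For a square $Q$, $3Q$ is the concentric square with triple side.
\item $\Per(P;\cdot)$ is the perimeter measure of a set $P$. For $BV$ functions we refer to \cite{AFP}.
\item $u^t:=u*\varrho_t$, where $\varrho_t:=t^{-2}\varrho(\cdot/t)$ and $\varrho\geq0$ is a fixed radial mollifier supported in $B_1(0)$.
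\item $C$ is a constant which may change from line to line. Unless otherwise stated it depends only on $W$ and $\varrho$.
\end{itemize}

\section{Main results}

\subsection{Wells, twins and surface densities}
Let $U_1,\dots,U_N$ be $m\times2$ matrices. We consider two cases:
\begin{itemize}
\item[(F)] $m=2$, $G=SO(2)$ and $\det U_i>0$ for all $i$;
\item[(N)] $m\geq1$ and $G=\{{\rm Id}\}$.
\end{itemize}
The wells $K_i:=GU_i$ are supposed to be distinct, and $K:=\cup_iK_i$. Throughout the paper $W:\RR^{m\times2}\to[0,\infty[$ is continuous and, for some $c\geq1$,
\begin{equation}\label{hyp}
W(gF)=W(F)\quad\hbox{and}\quad c^{-1}\dist^2(F,K)\leq W(F)\leq c\,\dist^2(F,K)
\end{equation}
for all $F$ and all $g\in G$. We set $E_\eps(u;O):=\infty$ if $u\not\in H^2(O;\RR^m)$.

A {\em twin} is a continuous map $\ell:\RR^2\to\RR^m$ of the form
$$
\ell(x)=F^\pm x\quad\hbox{for }\pm x\cdot\nu\geq0,
$$
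with $|\nu|=1$, $F^\pm\in K$ and $F^+\not=F^-$. A well has no rank-one connections, so $F^+$ and $F^-$ lie in different wells. {\em Up to the action of $G$ there are finitely many twins.} This is clear in case (N). In case (F), $\nu$ solves one of the nontrivial quadratic equations $|U_i\nu^\perp|^2=|U_j\nu^\perp|^2$, and it determines the relative rotation.

For an open set $O$, let $\YY(O)$ be the class of all $v\in W^{1,\infty}(O;\RR^m)$ with $\nabla v\in BV(O;K)$, and let $S_v$ be the set of approximate jump points of $\nabla v$. For $x\in S_v$ the maps $t^{-1}(v(x+t\,\cdot)-v(x))$ converge locally uniformly, as $t\to0$, to a twin $\ell_x$. In particular $\HH(S_v)\leq C|D\nabla v|(O)$.

To a twin $\ell$ we associate two numbers, both invariant under $G$. The first involves no boundary condition:
$$
k_0(\ell):=\inf\Big\{\liminf_{n\to\infty}E_{\eps_n}(u_n;Q^\nu):\eps_n\to0,\ u_n\to\ell\hbox{ in }L^1(Q^\nu;\RR^m)\Big\}.
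$$
The second is defined through the local Dirichlet problems
$$
\mm_t(u;O):=\inf\Big\{E_t(u^t+\phi;O):\phi\in C_c^\infty(O;\RR^m)\Big\},
$$
namely
\begin{equation}\label{defk}
k(\ell):=\inf_{L,t>0}{1\over L}\,\mm_t\big(\ell;\{|x\cdot\nu^\perp|<L/2\}\big)=\lim_{t\to0}\mm_t(\ell;Q^\nu).
\end{equation}
To check the last equality, note that the quotient depends only on $L/t$ and that $e_t(\ell^t)=0$ where $|x\cdot\nu|>t$. Hence $\mm_t(\ell;Q^\nu)\geq k(\ell)$ for $t<1/2$. The converse inequality in the limit is obtained by placing rescaled copies of one test function side by side.

\subsection{Integral representation theorems}
We begin with compactness and two bounds.

\begin{proposition}\label{P}
Let $O$ be a bounded Lipschitz domain and let $\eps_n\to0$.
\begin{itemize}
\item[(a)] If $\sup_nE_{\eps_n}(u_n;O)<\infty$ then, up to a subsequence and to additive constants, $u_n\to v$ in $H^1$ with $v\in\YY(O)$. Moreover $k_0(\ell)>0$ for every twin $\ell$.
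\item[(b)] If $u_n\to v\in\YY(O)$ in $L^1$ then, for every open set $A\subset O$,
$$
\liminf_{n\to\infty}E_{\eps_n}(u_n;A)\geq\int_{S_v\cap A}k_0(\ell_x)\,d\HH.
$$
\item[(c)] If $v\in\YY(O)$ and $Q\Subset O$ is an open square then
$$
\limsup_{t\to0}\mm_t(v;Q)\leq\int_{S_v\cap Q}k(\ell_x)\,d\HH+C\HH(S_v\cap\partial Q).
$$
\item[(d)] If $v\in\YY(O)$, there are $v_n\to v$ in $L^1$ with $\limsup_nE_{\eps_n}(v_n;O)\leq\int_{S_v}k(\ell_x)\,d\HH$.
\end{itemize}
\end{proposition}

The central result of the paper is that the two bounds coincide.

\begin{theorem}\label{T1}
If \eqref{hyp} holds then $k_0(\ell)=k(\ell)$ for every twin $\ell$.
\end{theorem}

\begin{theorem}\label{T2}
If \eqref{hyp} holds and $\Omega\subset\RR^2$ is a bounded Lipschitz domain, then $E_\eps(\cdot;\Omega)$ $\Gamma$-converges in $L^1(\Omega;\RR^m)$, as $\eps\to0$, to
$$
E_0(v;\Omega):=\begin{cases}\displaystyle\int_{S_v}k(\ell_x)\,d\HH(x)&\hbox{if }v\in\YY(\Omega),\\ \infty&\hbox{otherwise.}\end{cases}
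$$
\end{theorem}

\begin{remark}
Thus junctions carry no energy in the limit and create no interaction between the interfaces which meet there. Wetting of an interface by other phases, and its replacement by a fine pattern of other interfaces, are not excluded. They are accounted for in \eqref{defk}.
\end{remark}

\subsection{Application to periodic profiles}
Let $k_{\rm per}(\ell)$ be the infimum of $L^{-1}E_1(u;\{|x\cdot\nu^\perp|<L/2\})$, understood as an integral, over all $L>0$ and all $u\in H^2_{\rm loc}(\RR^2;\RR^m)$ such that $u-\ell$ has period $L\nu^\perp$ and $\nabla u=F^\pm$ for $\pm x\cdot\nu$ large. Rescaling such maps gives $k_0\leq k_{\rm per}$, and periodic extension of test functions gives $k_{\rm per}\leq k$. Hence we have

\begin{corollary}
If \eqref{hyp} holds then $k_0(\ell)=k_{\rm per}(\ell)$ for every twin $\ell$.
\end{corollary}

\begin{remark}
For two wells in case (N), this is the periodic cell formula of \cite{CFL,De}, now obtained for planar potentials satisfying \eqref{hyp} and nothing else. For two wells in case (F), Theorem \ref{T2} removes the star-shapedness assumed in \cite{CS2}. The domain need not even be simply connected.
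\end{remark}

\section{Auxiliary results}

\subsection{Regularization}
We recall the theorem of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM}, written after a linear change of variables. It is trivial in case (N).

\begin{theorem}\label{FJM}
If $B$ is a ball or a square and $u\in H^1(B;\RR^m)$ then, for each $i$,
$$
\min_{F\in K_i}\int_B|\nabla u-F|^2dx\leq C\int_B\dist^2(\nabla u,K_i)\,dx.
$$
\end{theorem}

Fix $\theta_0>0$ such that the wells are more than $4\theta_0$ apart and, in case (F), the determinant has a positive lower bound on the $2\theta_0$-neighborhood of $K$. Where $\theta_0<\dist(\nabla u,K_i)<2\theta_0$ we have $|\nabla^2u|\leq Ce_\eps(u)$. So, by the coarea formula, for every Borel set $A$,
\begin{equation}\label{coarea}
\int_{\theta_0}^{2\theta_0}\Per\big(\{\dist(\nabla u,K_i)<\theta\};A\big)\,d\theta\leq C\int_Ae_\eps(u)\,dx.
\end{equation}
For smooth $u$ the same bound holds for the length of the level sets.

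\begin{lemma}\label{Lreg}
Let $B$ be a ball of radius $t$, or a square of side $t$, and let $\mu:=E_\eps(u;B)<\infty$. Then
$$
\min_{F\in K}\int_B|\nabla u-F|^2dx\leq C\big(\eps\mu+\min\{t^2,\mu^2\}\big).
$$
For $u\in\YY(B)$ the same holds with $\eps=0$ and $\mu:=\HH(S_u)$.
\end{lemma}

\begin{proof}
By \eqref{coarea} there are disjoint sets $P_i=\{\dist(\nabla u,K_i)<\theta_i\}$, with $\theta_0<\theta_i<2\theta_0$, whose perimeter in $B$ is at most $C\mu$. Say that $P_1$ has the largest area. The relative isoperimetric inequality gives $|P_i|\leq C\min\{t^2,\mu^2\}$ for $i\geq2$. Since $\dist^2(\nabla u,K_1)\leq CW(\nabla u)+C\sum_{i\geq2}1_{P_i}$, we conclude by Theorem \ref{FJM}. For $u\in\YY(B)$ take $P_i=\{\nabla u\in K_i\}$.
\end{proof}

By \eqref{hyp} and the Cauchy--Schwarz inequality, every $u\in H^1(B_t(x);\RR^m)$ satisfies
\begin{equation}\label{moll}
e_t(u^t)(x)\leq Ct^{-3}\min_{F\in K}\int_{B_t(x)}|\nabla u-F|^2dy.
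\end{equation}
Together with Lemma \ref{Lreg} and Fubini's theorem, this gives
\begin{equation}\label{moll2}
E_t(u^t;A)\leq CE_\eps(u;A(t))\ \hbox{ if }t\geq\eps,\qquad E_t(v^t;A)\leq C\HH(S_v\cap A(t))\ \hbox{ if }v\in\YY(A(t)).
\end{equation}

\subsection{Rigidity on balls of small energy}
The next lemma is proved by the method of rigid segments of \cite{CS2,CC,JL}. It needs no condition on the wells because it allows an exceptional set. We write
$$
\gamma(x,\rho):=\big(\eps E_\eps(u;B_\rho(x))\big)^{1/2}.
$$

\begin{lemma}\label{Lrig}
There exists $\eta_0>0$ with the following property. If $\rho\geq\eps$, $u$ is smooth on $\overline B_\rho(x)$ and $E_\eps(u;B_\rho(x))\leq\eta_0\rho$, then there is an affine map $T=T_{x,\rho}$ with $\nabla T\in K$ such that
\begin{equation}\label{phase}
\int_{B_\rho(x)}\dist^2(\nabla u,G\nabla T)\,dy\leq C\rho\,E_\eps(u;B_\rho(x))
\end{equation}
and $|u-T|\leq C\gamma(x,\rho)$ on $B_{\rho/2}(x)$ outside a set of measure at most $10^{-4}\rho^2$.
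\end{lemma}

\begin{proof}
By scaling we may take $x=0$ and $\rho=1$. Write $B_r:=B_r(0)$, $\mu:=E_\eps(u;B_1)$ and $\gamma:=\sqrt{\eps\mu}$. By Lemma \ref{Lreg}, after adding a constant to $u$, there is $F\in K$ with $\|u-F\cdot\|^2_{H^1(B_1)}\leq C\mu$. We will find $T$ with $\nabla T\in GF$, so \eqref{phase} will hold.

Set $d:=\dist(\nabla u,GF)$. Choose $\theta\in]\theta_0,2\theta_0[$ such that $\Gamma:=\{d=\theta\}$ satisfies $\HH(\Gamma)\leq C\mu$, and let $Z:=\{d\geq\theta\}$. Then
\begin{equation}\label{Z}
\int_Z(1+|\nabla u|^2)\,dy\leq C\mu,\qquad\int_{B_1\setminus Z}d\,dy\leq C\gamma,\qquad\HH(u(\Gamma))\leq C\mu.
\end{equation}
We use two elementary facts on a bounded convex set $Y$. The pairs $(y,z)\in Y^2$ such that $[y,z]$ meets a given set $A$ have measure at most $C\HH(A)$. Also, $\iint_{Y^2}\int_{[y,z]}f\,d\HH\,dy\,dz\leq C\int_Yf$ for $f\geq0$.

Outside a set of pairs $(y,z)\in B_{1/2}^2$ of measure $C\mu$, the segment $[y,z]$ avoids $Z$. In case (N) we then have $|u(y)-u(z)-F(y-z)|\leq\int_{[y,z]}d$, and the lemma follows from Chebyshev's inequality on fixing a suitable $z$. In case (F) we have
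\begin{equation}\label{up}
|u(y)-u(z)|\leq|F(y-z)|+\int_{[y,z]}d\,d\HH,
\end{equation}
and we need a converse inequality.

Choose $r\in]{9\over10},1[$ such that $|u-F\cdot|\leq C\sqrt\mu$ on $\partial B_r$. If $\eta_0$ is small, $u(\partial B_r)$ avoids $Y:=F(B_{3/4})$ and $u|_{B_r}$ has degree one on $Y$. As $\det\nabla u\geq1/C$ outside $Z$, every point of $Y\setminus u(Z)$ has exactly one preimage in $B_r$. For $Z^*:=B_r\cap u^{-1}(Y\cap u(Z))$, the degree formula gives $\int_{Z^*}\det\nabla u=|Y\cap u(Z)|$, whence $|Z^*|\leq C\mu$ by \eqref{Z}. So
$$
X:=\{y\in B_{1/2}:u(y)\in Y\setminus u(Z)\}
$$
satisfies $|B_{1/2}\setminus X|\leq C\mu$, and $u$ is injective on $X$ with Jacobian at least $1/C$.

Let $y,z\in X$ be such that $[u(y),u(z)]$ avoids $u(\Gamma)$. This excludes a set of pairs of measure $C\mu$. Lift this segment through $u$, starting from $y$. The lift can reach neither $\Gamma$ nor $\partial B_r$. It therefore stays in $B_r\setminus Z$, is defined on the whole segment, and ends at $z$. Outside $Z$ we have $|F(\nabla u)^{-1}\xi|\leq(1+Cd)|\xi|$, so
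\begin{equation}\label{down}
|F(y-z)|\leq|u(y)-u(z)|+C\int_{[u(y),u(z)]}d^*\,d\HH,
\end{equation}
where $d^*(\xi)$ is the sum of $d$ over $u^{-1}(\xi)\cap B_r\setminus Z$. By the area formula, $\int d^*\leq C\gamma$.

Given $\beta>0$, \eqref{up}, \eqref{down} and Chebyshev's inequality show that, for $\eta_0$ small,
\begin{equation}\label{pair}
\big||u(y)-u(z)|-|F(y-z)|\big|\leq C\gamma/\beta
\end{equation}
outside a set of pairs of measure $\beta$. Take for $\beta$ a small absolute constant. By Fubini's theorem there are $y_0,y_1,y_2$, within $10^{-2}$ of $0,e_1/4,e_2/4$, which satisfy \eqref{pair} with one another and with all $y\in B_{1/2}$ outside a set of measure $10^{-4}$. Define $A$ by $AF(y_i-y_0)=u(y_i)-u(y_0)$ for $i=1,2$. By polarization,
$$
A^TA={\rm Id}+O(\gamma)\quad\hbox{and}\quad A^T(u(y)-u(y_0))=F(y-y_0)+O(\gamma)
$$
for these $y$. Hence $u(y)=u(y_0)+gF(y-y_0)+O(\gamma)$ for some $g\in O(2)$. Since $u$ is close to $F\cdot$ in $L^2$, $g$ is close to the identity, and so $g\in SO(2)$.
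\end{proof}

An affine map which is small on a fixed proportion of a ball is small on the whole ball. Consequently, for balls to which Lemma \ref{Lrig} applies,
\begin{equation}\label{chain}
|T_{x,\rho}(x)-T_{x',\rho'}(x)|+\rho|\nabla T_{x,\rho}-\nabla T_{x',\rho'}|\leq C\big(\gamma(x,\rho)+\gamma(x',\rho')\big)
\end{equation}
whenever $\rho\leq\rho'\leq2\rho$ and $|x-x'|\leq\rho/2$. Moreover, on $B_\rho(x)$ the map $u$ is uniformly within $C\rho\|\nabla^2u\|_{L^2(B_\rho(x))}$ of an affine map, so that
\begin{equation}\label{bottom}
|u(x)-T_{x,\rho}(x)|\leq C\gamma(x,\rho)\quad\hbox{if }\eps\leq\rho\leq2\eps.
\end{equation}

\section{Proof of the main results}

\subsection{Proof of Proposition \ref{P}}
(a) Let $t:=\eps_n^{1/3}$ and $\mu_x:=E_{\eps_n}(u_n;B_{2t}(x))$. By Lemma \ref{Lreg},
$$
|\nabla^2u_n^t(x)|\leq Ct^{-2}\big(\sqrt{\eps_n\mu_x}+\mu_x\big)\quad\hbox{and}\quad\int_{B_t(x)}|\nabla u_n-\nabla u_n^t|^2dy\leq Ct\mu_x.
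$$
Integrating over $x\in O'\Subset O$, we get $\int_{O'}|\nabla^2u_n^t|\leq CE_{\eps_n}(u_n;O)+o(1)$, and $\nabla u_n-\nabla u_n^t\to0$ in $L^2_{\rm loc}$. So a subsequence of $\nabla u_n$ converges in measure. It converges in $L^2(O)$ because $\dist(\nabla u_n,K)\to0$ in $L^2(O)$. The limit is $\nabla v$ with $v\in\YY(O)$ and $|D\nabla v|(O)\leq C\liminf_nE_{\eps_n}(u_n;O)$. The last bound shows that $k_0>0$.

(b) We use the blow-up argument of \cite{FM}. Passing to a subsequence, we may assume that the lower limit is a finite limit and that $e_{\eps_n}(u_n)dx$ converges weakly$^*$ in $A$ to a measure $\mu$. At $\HH$-a.e. $x\in S_v\cap A$, the density of $\mu$ with respect to $\HH|_{S_v}$ is $\lim_{\rho\to0}\rho^{-1}\mu(x+\rho Q^\nu)$, where $\nu$ is the normal of $\ell_x$. Take $\rho_j\to0$ such that the boundaries of these squares are $\mu$-null, and let $n_j\to\infty$ fast enough. The maps $\rho_j^{-1}(u_{n_j}(x+\rho_j\,\cdot)-v(x))$, with parameters $\eps_{n_j}/\rho_j$, show that the density is at least $k_0(\ell_x)$.

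(c) The construction is of the same kind as in \cite{Po1}. Fix $\sigma\in]0,{1\over8}[$. By \eqref{defk} there is $L\geq1/\sigma$ such that each twin $\ell$ admits $\phi_\ell\in C_c^\infty(LQ^\nu;\RR^m)$ with $E_1(\ell^1+\phi_\ell;LQ^\nu)\leq(k(\ell)+\sigma)L$. We take $\phi_{g\ell}=g\phi_\ell$ for $g\in G$.

By rectifiability and Egorov's theorem, $S_v\cap Q$ is, up to a set of length $\sigma$, a finite disjoint union of compact sets $H$ with three properties. On $H$ the twin $\ell_x$ is constant modulo $G$, with normal $\nu$. The convergence of the blow-ups to $\ell_x$ is uniform for $x\in H$. Finally, $H$ lies on the graph of a ${1\over4}$-Lipschitz function of $x\cdot\nu^\perp$.

Given $t>0$, let $x_1$ be the first point of $H$ in the direction $\nu^\perp$, and let $x_{j+1}$ be the first point of $H$ with $(x_{j+1}-x_j)\cdot\nu^\perp\geq Lt$. Set $z_j:=x_j+{Lt\over2}\nu^\perp$. The squares $z_j+LtQ^\nu$ are disjoint and their closures cover $H$. Their sides add up to at most $\HH(H)+o(1)$, since their projections lie in the $Lt$-neighborhood of the projection of $H$. For small $t$, the squares coming from all the sets $H$ are disjoint and contained in $Q$.

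On each square we add $t\phi_{\ell_{x_j}}((\cdot-z_j)/t)$ to $v^t$. After rescaling, the first and second derivatives of $v^t$ there are uniformly close to those of $\ell_{x_j}^1$. So the energy of the square is at most $(k(\ell_{x_j})+\sigma+o(1))Lt$. Each square contains a length at most $Ct$ of $H$ within distance $t$ of its boundary. By \eqref{moll2}, the energy of the rest of $Q$ is thus at most
$$
C\big(\sigma+\HH(S_v)/L+\HH(S_v\cap\partial Q)\big)+o(1).
$$
We conclude by letting $t\to0$ and then $\sigma\to0$.

(d) We repeat this construction with $Q$ replaced by $O$ and $t=\eps_n$. As $O$ is Lipschitz, there is a smooth vector field $X$, vanishing near the sets $H$, such that $\Psi_t:={\rm id}+tX$ satisfies $B_{2t}(\Psi_t(x))\subset O$ for $x\in O$ and small $t$. We use $v^t\circ\Psi_t$ in place of $v^t$. Since $e_t(v^t\circ\Psi_t)\leq Ce_t(v^t)\circ\Psi_t+O(t)$, the estimate outside the squares is unchanged, except that there is no boundary term. A diagonal argument in $\sigma$ gives (d). \qed

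\subsection{Cutting out a local Dirichlet problem}
Let $\ell$ be a twin with $\nu=e_2$ and let $\Lambda,\eta>0$. Set
$$
\Sigma:=]-1,1[^2,\qquad I_0:=]-{\textstyle{1\over2}},{\textstyle{1\over2}}[,\qquad V(a,\rho):=\{x\in\Sigma:|x_1-a|<\rho\}.
$$
For $u$ smooth on $\overline\Sigma$, let $\mu$ be the measure $e_\eps(u)dx$ on $\Sigma$, and let $\omega:=\|u-\ell\|_{L^2(\Sigma)}+\sqrt\eps$.

\begin{definition}\label{Dgood}
Let $s\geq\eps$. A point $a\in I_0$ is {\em $s$-good} if there is $h_a\in[-{1\over8},{1\over8}]$ such that, for all $\rho>0$,
\begin{eqnarray}
&&\mu(V(a,\rho))\leq\Lambda\rho;\label{g1}\\
&&\mu\big(V(a,\rho)\cap\{|x_2-h_a|>\rho+s\}\big)\leq\eta\rho.\label{g2}
\end{eqnarray}
\end{definition}

Thus $s$ bounds the thickness of the transition layer seen from the line $x_1=a$. Between two such lines we can cut out a competitor for \eqref{defk}.

\begin{proposition}\label{Pcut}
There are $\eta_1>0$ and $C_1$, depending only on $W$, $\varrho$ and $\Lambda$, with the following property. Assume that $\eta,\omega\leq\eta_1$, and that $a<b$ are $s$-good with $L:=b-a\leq10^{-2}$ and $s\leq10^{-3}L$. Then there is a rectangle $R=]a,b[\times]y^-,y^+[\subset I_0^2$ such that
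\begin{equation}\label{collar}
\mu\big((\partial R)(\rho)\big)\leq C_1\rho\quad\hbox{for }0<\rho\leq L
\end{equation}
and, for all $t\in[\eps,s]$ and all $\sigma\in]0,1[$,
\begin{equation}\label{cut}
k(\ell)L\leq\mm_t(u;R_t)+C_1\sigma L+{C_1\Delta\over\sigma^2t}.
\end{equation}
Here $R_t:=\{x\in R:\dist(x,\partial R)>t\}$ and $\Delta:=\eps\eta L+\omega^2L^2+s^2\log(L/s)$.
\end{proposition}

\begin{proof}
Set $p:=(a,h_a)$ and $q:=(b,h_b)$. Constants may depend on $\Lambda$ but not on $\eta$. We take $\eta_1$ so small that Lemma \ref{Lrig} applies to all the balls used below.

\medskip\noindent{\bf Step 1. Choice of the rectangle.}
Let $x=(a,x_2)$ with $|x_2|\leq{1\over2}$ and $|x-p|\geq4s$, and let $\eps\leq\rho\leq|x-p|/4$. By \eqref{g2}, $\mu(B_\rho(x))\leq\eta\rho$. We claim that
\begin{equation}\label{grad}
|\nabla T_{x,\rho}-F^\pm|\leq C\big(\sqrt{\eps\eta/\rho}+\omega\big),
\end{equation}
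where $\pm$ is the sign of $x_2-h_a$. For $x=(a,\pm{1\over2})$ and $\rho={1\over16}$ this follows from Lemma \ref{Lrig} and the definition of $\omega$. In general we join $B_\rho(x)$ to this ball by a chain: first we double the radius until it reaches $|x-p|/4$, and then we move away from $p$ with radii comparable to the distance from $p$. There are boundedly many balls of each dyadic size, so \eqref{chain} gives \eqref{grad}. In particular $\nabla T_{x,\rho}\in GF^\pm$. The same holds on the line $x_1=b$.

We have $|h_a-h_b|\leq10L$. Otherwise \eqref{g2} at $b$ gives $\mu(B_{4L}(p))\leq5\eta L$. By Lemma \ref{Lreg}, $\nabla u$ would then be close in mean to a single matrix on $B_{4L}(p)$. This contradicts \eqref{phase} for the two balls $B_{L/2}(p\pm2Le_2)$.

By \eqref{g2} with $\rho=3L$ and the weak maximal inequality in the variable $x_2$, there are $y^\pm$ with $30L<\pm(y^\pm-h_a)<31L$ and
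$$
\mu\big(V(a,3L)\cap\{|x_2-y^\pm|<\rho\}\big)\leq C\eta\rho\quad\hbox{for }0<\rho\leq L.
$$
This defines $R$, and \eqref{collar} follows with \eqref{g1}.

The points $p$ and $q$ divide $\partial R$ into an upper and a lower arc, to which we attach the signs $+$ and $-$. For $x\in\partial R$ set $D(x):=\min\{L,|x-p|,|x-q|\}$. If $D(x)\geq4\max\{s,\rho\}$ and $\rho\geq\eps$, then $\mu(B_\rho(x))\leq C\eta\rho$ and \eqref{grad} holds. (From a horizontal side, the chain first goes to a corner with radii $L/4$.) By Fubini's theorem we also have
\begin{equation}\label{mean}
\int_{\partial R\cap\{D\geq4\max\{s,\rho\}\}}\gamma(x,\rho)^2\,d\HH(x)\leq C\eps\eta\rho^2.
\end{equation}
Finally, since $e_\eps(u)$ is continuous, letting $\rho\to0$ in the bounds on $\mu$ gives
\begin{equation}\label{line}
\int_{\partial R}e_\eps(u)\,d\HH\leq C\quad\hbox{and}\quad\int_{\partial R\cap\{D\geq4s\}}e_\eps(u)\,d\HH\leq C\eta.
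\end{equation}

\medskip\noindent{\bf Step 2. Increments along $\partial R$.}
Let $\tau$ be the unit tangent to $\partial R$ and set $f:=(\nabla u-F^\pm)\tau$. Denote by $x_\rho$ the point at arclength $\rho$ after $x$, and by $f_\rho(x)$ the integral of $f$ from $x$ to $x_\rho$. By \eqref{line},
\begin{equation}\label{core}
\int_A|f|^2d\HH\leq C(\HH(A)+\eps)\quad\hbox{for every arc }A.
\end{equation}
Let $\rho\geq\eps$ and $D(x)\geq16\max\{s,\rho\}$. Then $f_\rho(x)=u(x_\rho)-u(x)-F^\pm(x_\rho-x)$, and \eqref{chain} and \eqref{bottom} give
\begin{equation}\label{inc}
|f_\rho(x)|\leq\rho|\nabla T_{x,2\rho}-F^\pm|+C\sum_{j\geq-1,\ 2^{-j}\rho\geq\eps}\big(\gamma(x,2^{-j}\rho)+\gamma(x_\rho,2^{-j}\rho)\big).
\end{equation}
With \eqref{grad} this yields $|f_\rho(x)|\leq C(\sqrt{\eps\eta\rho}+\omega\rho)$. An arbitrary arc can be split into boundedly many arcs of length at most $Cs$, on which we use \eqref{core}, and arcs of the preceding type, with boundedly many of each dyadic length. Hence
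\begin{equation}\label{sup}
|f_\rho(x)|\leq C\big(s+\sqrt{\eps\eta\rho}+\omega\rho\big)\quad\hbox{for all }x\in\partial R\hbox{ and }\rho\leq L_*:=\HH(\partial R).
\end{equation}

Next we show that, for $0<\rho\leq L_*$,
\begin{equation}\label{far}
\int_{\{D\geq32\max\{s,\rho\}\}}|f_\rho|^2d\HH\leq C\rho^2\Big(\eps\eta\log^2{2L_*\over\rho}+\omega^2L\Big).
\end{equation}
For $\rho\geq\eps$, \eqref{chain} and \eqref{grad} give
$$
|\nabla T_{x,2\rho}-F^\pm|\leq C\sum_{j\geq1,\ 2^j\rho\leq D(x)/4}{\gamma(x,2^j\rho)\over2^j\rho}+C\sqrt{\eps\eta\over D(x)}+C\omega.
$$
By \eqref{mean}, each term of this sum has $L^2$ norm at most $C\sqrt{\eps\eta}$, and the sum in \eqref{inc} has $L^2$ norm at most $C\rho\sqrt{\eps\eta}$. This proves \eqref{far}, even with $16$ in place of $32$. For $\rho<\eps$ we compare $f$ with its mean over an adjacent segment of length $\eps$ on the same side of $R$:
$$
\|f\|_{L^2(D\geq31s)}\leq C\eps^{-1}\|f_\eps\|_{L^2(D\geq16s)}+C\eps\|\nabla^2u\|_{L^2(D\geq16s)}.
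$$
The last term is at most $C\sqrt{\eps\eta}$ by \eqref{line}, and \eqref{far} follows from the case $\rho=\eps$.

The rest of $\partial R$ has length at most $C\max\{s,\rho\}$. The integral of $|f_\rho|^2$ over it is at most $C\rho^2s$ if $\rho\leq s$, by \eqref{core}. It is at most $C\rho(s^2+\eps\eta\rho+\omega^2\rho^2)$ if $\rho\geq s$, by \eqref{sup}. Altogether,
\begin{equation}\label{half}
\int_0^{L_*}\|f_\rho\|^2_{L^2(\partial R)}{d\rho\over\rho^2}\leq C\Delta.
\end{equation}

\medskip\noindent{\bf Step 3. Extension outside $R$.}
Applying \eqref{sup} to the two arcs between $p$ and $q$, we get $|u(q)-u(p)-F^\pm(q-p)|\leq C\sqrt\Delta$ for both signs. Subtracting gives $|h_b-h_a|\leq C\sqrt\Delta$.

Let $\psi$ be the affine function with $\psi(a)=0$ and $\psi(b)=h_b-h_a$. Let $\zeta_1$ be a cut-off function between $[a,b]$ and its $\sigma L$-neighborhood, and $\zeta_2$ one between $[y^-,y^+]$ and its $L$-neighborhood. Define
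$$
\ell_*(x):=u(p)+\ell\big(x-p-\zeta_1(x_1)\zeta_2(x_2)\psi(x_1)e_2\big).
$$
The interface of $\ell_*$ is the graph $\Gamma$ of $h_a+\zeta_1\psi$, which meets $\partial R$ exactly at $p$ and $q$. On $\partial R$, the function $w:=u-\ell_*$ vanishes at $p$ and satisfies $|\partial_\tau w-f|\leq C\sqrt\Delta/L$. By \eqref{sup} and \eqref{half},
$$
\|w\|^2_{L^\infty(\partial R)}+[w]^2_{H^{1/2}(\partial R)}\leq C\Delta.
$$
The aspect ratio of $R$ lies between $60$ and $62$. So the trace theorem and a cut-off give an extension $w\in H^1(\RR^2\setminus\overline R;\RR^m)$, supported in $R(\sigma L)$, with $\int|\nabla w|^2\leq C\Delta/\sigma^2$.

Define $v\in H^1_{\rm loc}(\RR^2;\RR^m)$ by $v:=u$ in $R$ and $v:=\ell_*+w$ elsewhere. Outside $R$ set $d:=|\nabla v-F^\pm|$, with the sign $+$ above $\Gamma$ and $-$ below. Then $\int_{\RR^2\setminus R}d^2\leq C\Delta/\sigma^2$.

\medskip\noindent{\bf Step 4. Conclusion.}
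Let $A:=]a-\sigma L-2t,b+\sigma L+2t[\times\RR$. The map $v^t$ equals $u^t$ in $R_t$, and equals $u(p)+\ell^t(\cdot-p)$ outside a compact subset of $A$. By \eqref{defk},
$$
k(\ell)L\leq\mm_t(u;R_t)+\int_{A\setminus R_t}e_t(v^t)\,dx.
$$
We estimate the integral by \eqref{moll}. The balls $B_{10s}(p)$ and $B_{10s}(q)$ contribute at most
$$
{C\over t}\int_{B_{11s}(p)\cup B_{11s}(q)}(1+|\nabla v|^2)\,dx\leq{C\over t}\Big(s^2+\eps s+{\Delta\over\sigma^2}\Big),
$$
where we used \eqref{g1}. Let $x$ be any other point of $A\setminus R_t$. If $B_t(x)$ meets $R$, it is contained in a ball $B_{2t}(x')$ with $x'\in\partial R$ and $D(x')\geq8s$, on which \eqref{phase} holds with the well $GF^\pm$. Theorem \ref{FJM} therefore gives
$$
e_t(v^t)(x)\leq{C\over t^3}\int_{B_t(x)\setminus R}d^2dy+{C\over t}1_{(\Gamma\setminus R)(t)}(x)+{C\over t^2}\mu(B_{3t}(x))1_{\{\dist(x,\partial R)\leq t\}}.
$$
The integrals of these three terms are at most $C\Delta/(\sigma^2t)$, $C(\sigma L+\sqrt\Delta+t)$ and, by \eqref{collar}, $Ct$. Since $\eps\leq t\leq s\leq\sqrt\Delta$, \eqref{cut} follows.
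\end{proof}

\subsection{Changing the parameter}
Set $\Theta:=\max_\ell k(\ell)/k_0(\ell)$. By Proposition \ref{P}, $1\leq\Theta<\infty$. {\em From now on $\ell$ is a twin which realizes this maximum and has the least value of $k_0$ among those which do.} We write $k_0:=k_0(\ell)$ and $k:=k(\ell)=\Theta k_0$, and we choose coordinates such that $\nu=e_2$.

There is $\lambda>0$ such that every twin $\ell'$ satisfies
\begin{equation}\label{extr}
k(\ell')\leq\Theta k_0(\ell')\quad\hbox{and}\quad k(\ell')+\lambda k_0\leq(\Theta+\lambda)k_0(\ell').
\end{equation}
Indeed, if the first inequality is an equality then $k_0\leq k_0(\ell')$. For the finitely many other classes of twins it suffices to take $\lambda$ small.

The second inequality in \eqref{extr} will control the length of the interface. Let $P_\theta:=\{\dist(\nabla u,GF^+)<\theta\}$. For $\delta\in]0,{1\over4}[$ and an open square $Q$ of side $r$, set $\partial_\delta Q:=(\partial Q)(\delta r)$ and
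\begin{eqnarray*}
{\rm p}(u;Q)&:=&\sup_{\theta_0<\theta<2\theta_0}\ \min_P\Big\{\Per(P;Q)+{1\over\delta r}|(P\triangle P_\theta)\cap Q|\Big\},\\
{\rm d}(u;Q)&:=&\big(k_0\,{\rm p}(u;Q)-E_\eps(u;Q)\big)^+.
\end{eqnarray*}

The convergence in Proposition \ref{P}(c) is not uniform in $v$. The next lemma nevertheless provides one value of $t$ for a whole family of squares. Its proof uses a limiting distribution of local patterns, in the spirit of \cite{AlM}.

\begin{lemma}\label{Lpar}
There is a constant $C_2$ such that, for every $\delta\in]0,{1\over4}[$, there is an integer $j_0$ with the following property. If $\QQ$ is a finite family of axis-parallel squares of the same side $r\geq j_0\eps$, and $u$ is of class $H^2$ on each $3Q$, then for some $t\in[r/j_0,r]$,
$$
\sum_{Q\in\QQ}\Big(\mm_t(u;Q)+\lambda\,{\rm d}(u;Q)\Big)\leq\sum_{Q\in\QQ}\Big(\Theta E_\eps(u;Q)+C_2E_\eps(u;\partial_\delta Q)+\delta E_\eps(u;3Q)\Big).
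$$
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Write $\mu:=E_\eps(u;3Q)$. By Lemma \ref{Lreg} and \eqref{moll}, testing ${\rm p}$ with $P=\emptyset$ or $P=Q$, we have for each integer $j\geq1$
\begin{equation}\label{crude}
\mm_{1/j}(u;Q)+{\rm p}(u;Q)\leq C_{j,\delta}\big(\eps\mu+\min\{1,\mu^2\}\big).
\end{equation}
Squares with $\mu=0$ can thus be discarded. For the others, set
$$
\alpha_j:={1\over\mu}\Big(\mm_{1/j}(u;Q)+\lambda\,{\rm d}(u;Q)-\Theta E_\eps(u;Q)-C_2E_\eps(u;\partial_\delta Q)\Big)^+
$$
if $j\leq1/\eps$, and $\alpha_j:=0$ otherwise. By \eqref{moll2} and \eqref{crude}, $\alpha:=(\alpha_j)_j$ belongs to a compact metrizable space $[0,C_\delta]^{\mathbb N}$.

We claim that, for a suitable $C_2$, {\em if $\eps_n\to0$ and the sequences $\alpha$ associated with $(\eps_n,u_n,Q)$ converge componentwise to $\bar\alpha$, then $\bar\alpha_j\to0$ as $j\to\infty$.} If $E_{\eps_n}(u_n;3Q)$ tends to $0$ or to $\infty$ along a subsequence, then $\bar\alpha=0$ by \eqref{crude}. Otherwise we may assume that it has a finite positive limit, that $E_{\eps_n}(u_n;Q)\to\mu_0$, and that $u_n\to v\in\YY(3Q)$ in $H^1$.

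For fixed $j$ we have $u_n^{1/j}\to v^{1/j}$ in $C^2(\overline Q)$, so $\limsup_n\mm_{1/j}(u_n;Q)\leq\mm_{1/j}(v;Q)$. Testing with $P=\{\nabla v\in GF^+\}$ gives $\limsup_n{\rm p}(u_n;Q)\leq\HH(S_v\cap Q)$. By Proposition \ref{P}(b) and the two inequalities in \eqref{extr},
$$
\int_{S_v\cap Q}k(\ell_x)\,d\HH+\lambda\big(k_0\HH(S_v\cap Q)-\mu_0\big)^+\leq\Theta\mu_0.
$$
Moreover $\HH(S_v\cap\partial Q)\leq C\liminf_nE_{\eps_n}(u_n;\partial_\delta Q)$. The claim now follows from Proposition \ref{P}(c), with $C_2$ independent of $\delta$.

Suppose that the lemma fails for some $\delta$. Then for each $n$ there are $\eps_n\leq1/n$, a map $u_n$ and a family $\QQ_n$ which violate the inequality for $t=1,{1\over2},\dots,{1\over n}$. Let $\pi_n$ be the law of $\alpha$ when $Q\in\QQ_n$ is drawn with probability proportional to $E_{\eps_n}(u_n;3Q)$. Then $\int\alpha_j\,d\pi_n\geq\delta$ for $j\leq n$. A weak limit $\pi$ of a subsequence satisfies $\int\alpha_j\,d\pi\geq\delta$ for all $j$. But each point of the support of $\pi$ is a limit of points in the supports of the $\pi_n$, so $\alpha_j\to0$ $\pi$-a.e. by the claim. This contradicts dominated convergence.
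\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We assume that $\Theta>1$ and reach a contradiction in five steps.

\subsection*{Step 1. An optimal sequence and the constants}
By scaling, diagonalization, density and Proposition \ref{P}(a), there are $\eps_n\to0$ and maps $u_n$, smooth on $\overline\Sigma$, such that $u_n\to\ell$ in $H^1(\Sigma)$ and the energy measures satisfy $\mu_n(\Sigma)\to2k_0$. Applying Proposition \ref{P}(b) to $\Sigma\setminus A$ we get
\begin{equation}\label{conc}
\limsup_{n\to\infty}\mu_n(A)\leq k_0\HH(A\cap\{x_2=0\})\quad\hbox{for every relatively closed }A\subset\Sigma.
\end{equation}
Set $\Lambda:=10^4k_0$ and $\Theta':=(1+\Theta)/2$. Fix $\sigma_0\in]0,1[$, and then $\eta\leq\eta_1$, such that
\begin{equation}\label{eta}
C_1\sigma_0+3C_1\eta/\sigma_0^2\leq k(1-1/\Theta').
\end{equation}
Three more parameters are chosen in this order: $\delta$ is small, $M$ is large depending on $\delta$, and $n$ is large depending on $\delta$ and $M$. The constants $C$ depend on none of them. We drop the index $n$, and $o(1)$ refers to $n\to\infty$. Note that $\omega=o(1)$.

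\subsection*{Step 2. A partition adapted to the thickness}
For $a\in I_0$ let $s(a)$ be the least $s\geq\eps$ such that $a$ is $s$-good, with $s(a):=\infty$ if there is none. The conditions of Definition \ref{Dgood} are closed in $(a,h_a,s)$. So the minimum exists and $s(\cdot)$ is lower semicontinuous.

Let $I_1,\dots,I_l$ be, from left to right, the maximal dyadic subintervals $I$ of $I_0$ such that
\begin{equation}\label{stop}
\big|\{a\in I:s(a)>|I|/M\}\big|>|I|/20.
\end{equation}
Every interval with $|I|<M\eps$ satisfies \eqref{stop}. Hence the $I_i$ form a finite partition of $I_0$, up to endpoints.

We have $\max_i|I_i|=o(1)$. To see this, fix a dyadic interval $I$. By \eqref{conc}, for large $n$ the condition \eqref{g1} can fail only with $\rho<|I|$. The weak maximal inequality and \eqref{conc} then give
\begin{equation}\label{badg1}
\big|\{a\in I:\hbox{\eqref{g1} fails for some }\rho\}\big|\leq12k_0|I|/\Lambda+o(1)\leq|I|/100.
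\end{equation}
Likewise, \eqref{g2} with $h_a=0$ and $s=|I|/M$ fails on a set of measure at most $4\eta^{-1}\mu(\{|x_2|\geq|I|/M\})=o(1)$. So $I$ does not satisfy \eqref{stop} for large $n$.

The parent of $I_i$ does not satisfy \eqref{stop}. We can therefore choose $a_i$ in the middle third of $I_i$ with $s(a_i)\leq2|I_i|/M$. We call the intervals $J=]a_i,a_{i+1}[$ {\em windows}, and write $\mu_J:=\mu(J\times]-1,1[)$. Since $|J|\geq{1\over3}\max\{|I_i|,|I_{i+1}|\}$, Proposition \ref{Pcut} applies to every window with $L=|J|$ and $s=6L/M$. It gives a rectangle $R$ with
\begin{equation}\label{Delta}
\Delta\leq\eps\eta L+CL^2M^{-2}\log M
\end{equation}
for large $n$. We also note that $\sum_J|J|=1-o(1)$ and $\sum_J\mu_J\leq k_0+o(1)$.

\subsection*{Step 3. Summing the local Dirichlet problems}
A window is {\em short} if $L\leq M^{7/4}\eps$, and {\em long} otherwise.

In a short window we take $t=\eps$. Let $\zeta$ be a cut-off function at scale $\eps$ between $R_{3\eps}$ and $R_{2\eps}$, and use the test function $\zeta(u-u^\eps)$. Locally, the $L^2$ norms of $\eps^{-2}(u-u^\eps)$ and $\eps^{-1}\nabla(u-u^\eps)$ are bounded by $C$ times that of $\nabla^2u$. So \eqref{moll2} and \eqref{collar} give
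$$
\mm_\eps(u;R_\eps)\leq\mu_J+C\mu\big((\partial R)(4\eps)\big)\leq\mu_J+C\eps\leq\mu_J+CL/M.
$$
By \eqref{Delta}, $\Delta/\eps\leq(\eta+CM^{-1/4}\log M)L\leq2\eta L$. From \eqref{cut} with $\sigma=\sigma_0$ and \eqref{eta} we obtain
\begin{equation}\label{short}
k|J|\leq\Theta'\mu_J.
\end{equation}

In a long window set $r_J:=M^{-3/2}L$, so that $r_J>M^{1/4}\eps\geq j_0\eps$. Let $\QQ_J$ be the family of those open squares $Q$ of a grid of side $r_J$ for which $3Q\subset J\times]-1,1[$. By averaging over translations, we choose the grid such that
\begin{equation}\label{slice}
\sum_{Q\in\QQ_J}\mu(\partial_\delta Q)\leq C\delta\mu_J.
\end{equation}
Let $t\in[r_J/j_0,r_J]\subset[\eps,s]$ be given by Lemma \ref{Lpar}. Up to a null set, the squares of $\QQ_J$ contained in $R_t$ cover $R_{3r_J}$. Adding test functions on these squares and using \eqref{moll2} and \eqref{collar}, we get
$$
\mm_t(u;R_t)\leq\sum_{Q\in\QQ_J}\mm_t(u;Q)+Cr_J.
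$$
By \eqref{Delta}, $\Delta/t\leq Cj_0(M^{-1/4}+M^{-1/2}\log M)L\leq\delta^3L$. Thus \eqref{cut} with $\sigma=\delta$, Lemma \ref{Lpar} and \eqref{slice} give
\begin{equation}\label{long}
k|J|+\lambda\sum_{Q\in\QQ_J}{\rm d}(u;Q)\leq\Theta\mu_J+C\delta(\mu_J+|J|).
\end{equation}

Let $\QQ$ be the union of the families $\QQ_J$. We add \eqref{short} and \eqref{long} over all windows. Since $k=\Theta k_0$, the main terms cancel. Since $\Theta'<\Theta$, what remains is
\begin{equation}\label{defect}
\sum_{Q\in\QQ}{\rm d}(u;Q)+\sum_{J\ \rm short}(\mu_J+|J|)\leq C\delta.
\end{equation}

\subsection*{Step 4. The energy concentrates along a graph}
Let $\Sigma_0:=I_0\times]-1,1[$ and $A:=\Sigma_0\setminus\cup_{Q\in\QQ}(Q\setminus\partial_\delta Q)$. The set $A$ is covered by:
\begin{itemize}
\item the sets $\partial_\delta Q$;
\item the columns over the short windows;
\item the strips $V(a,3r_J)$, where $a$ is an endpoint of a long window $J$;
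\item a neighborhood of $\partial\Sigma_0$ of width $o(1)$.
\end{itemize}
By \eqref{slice}, \eqref{defect}, \eqref{g1} and \eqref{conc} respectively, $\mu(A)\leq C\delta$. By \eqref{coarea} we can fix $\theta$ such that $P_\theta$ has finite perimeter in $\Sigma_0$ and $\Per(P_\theta;A)\leq C\delta$.

For $Q\in\QQ$ of side $r$, let $P_Q$ attain the minimum in the definition of ${\rm p}(u;Q)$ for this $\theta$. By slicing, there is a concentric square $Q'$ with $Q\setminus\partial_\delta Q\subset Q'\Subset Q$ on whose boundary the traces of $P_Q$ and $P_\theta$ differ on a length at most $(\delta r)^{-1}|(P_Q\triangle P_\theta)\cap Q|$. Let $P$ be equal to $P_Q$ in each $Q'$ and to $P_\theta$ elsewhere. Then
$$
k_0\Per(P;Q)\leq\mu(Q)+{\rm d}(u;Q)+k_0\Per(P_\theta;Q\cap A).
$$
Moreover $|P\triangle P_\theta|\leq C\max_Jr_J=o(1)$, so $P$ tends in measure to $\{x_2>0\}$. We can thus find $z^\pm$ with $\delta/4<\pm z^\pm<\delta/2$ such that adding $\{x_2>z^+\}$ to $P$ and removing $\{x_2<z^-\}$ creates a new boundary of length at most $\delta$. We keep the name $P$ for the resulting set. By \eqref{defect}, every subfamily $\QQ'\subset\QQ$ satisfies
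\begin{equation}\label{per}
k_0\Per\Big(P;\Sigma_0\setminus\bigcup_{Q\in\QQ\setminus\QQ'}Q\Big)\leq\sum_{Q\in\QQ'}\mu(Q)+C\delta.
\end{equation}
The choice $\QQ'=\QQ$ gives $\Per(P;\Sigma_0)\leq1+C\delta$.

Let $h$ be the left-continuous representative of the $BV$ function
$$
I_0\ni x_1\mapsto z^+-\big|\{x_2<z^+:(x_1,x_2)\in P\}\big|.
$$
Then $|h|\leq\delta/2$. Almost every vertical section of $1_P$ has at least one jump, so $|D_21_P|(\Sigma_0)\geq1$. Therefore
\begin{equation}\label{var}
|Dh|(I_0)\leq|D_11_P|(\Sigma_0)\leq\big(\Per(P;\Sigma_0)^2-1\big)^{1/2}\leq C\sqrt\delta.
\end{equation}
As $|D_21_P|(\Sigma_0)\leq1+C\delta$, the section has exactly one jump for $x_1$ in a set of measure at least $1-C\delta$. For almost every such $x_1$ this jump is at the height $h(x_1)$.

Let $\QQ'$ consist of the squares of $\QQ$ which meet the graph of $h$. The left-hand side of \eqref{per} is then at least $k_0(1-C\delta)$. Since $\mu(\Sigma_0)\leq k_0+o(1)$, the restriction $\mu'$ of $\mu$ to $\Sigma_0\setminus\cup_{Q\in\QQ'}Q$ satisfies
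\begin{equation}\label{off}
\mu'(\Sigma_0)\leq C\delta.
\end{equation}

\subsection*{Step 5. Contradiction with the stopping rule}
Let $X$ be the set of all $a\in I_0$ such that:
\begin{itemize}
\item[(i)] $a$ belongs to a long window, $\dist(a,\partial I_0)>\delta$, and $\dist(a,\partial J')\geq2r_{J'}$ for every long window $J'$;
\item[(ii)] \eqref{g1} holds and $\mu'(V(a,\rho))\leq\eta\rho$, for all $\rho>0$;
\item[(iii)] $|h(x_1)-h(a)|\leq|x_1-a|/4$ for all $x_1\in I_0$.
\end{itemize}
By \eqref{badg1}, \eqref{defect}, \eqref{var}, \eqref{off} and the weak maximal inequality,
\begin{equation}\label{X}
|I_0\setminus X|\leq{1\over100}+C\sqrt\delta<{1\over40}
\end{equation}
if $\delta$ is small enough.

We claim that {\em $s(a)\leq2r_J$ whenever $a\in X$ belongs to the window $J$.} We check \eqref{g2} with $h_a:=h(a)$ and $s:=2r_J\geq\eps$. For $\rho\geq\delta$, the set in \eqref{g2} lies in $\{|x_2|\geq\delta/2\}$, whose $\mu$-measure is $o(1)\leq\eta\delta$.

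Let $\rho<\delta$, so that $V(a,\rho)\subset\Sigma_0$. If a square $Q\in\QQ'$ of side $r$ meets $V(a,\rho)$, then (iii) gives
$$
|x_2-h(a)|\leq r+(\rho+r)/4\quad\hbox{for all }x\in Q.
$$
Either $r=r_J$, or $Q$ lies over another window and $r\leq\rho/2$ by (i). In both cases the right-hand side is at most $\rho+2r_J$. So the set in \eqref{g2} meets no square of $\QQ'$, and its measure is at most $\eta\rho$ by (ii). This proves the claim.

Call $I_i$ {\em balanced} if $1<i<l$ and both its neighbors have length at most $8|I_i|$. Each interval has at most two neighbors, so the intervals which are not balanced have total length at most ${1\over4}+o(1)\leq{1\over2}$. If $a\in X$ lies in a balanced interval $I_i$, its window has length at most $9|I_i|$, and the claim gives
$$
s(a)\leq18M^{-3/2}|I_i|\leq|I_i|/M.
$$
By \eqref{stop}, $|I_i\setminus X|>|I_i|/20$ for every balanced interval. Hence $|I_0\setminus X|>1/40$, which contradicts \eqref{X}. Thus $\Theta=1$. As $k_0\leq k$ for every twin by Proposition \ref{P}(d), the theorem is proved. \qed

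\subsection{Proof of Theorem \ref{T2}}
Let $\eps_n\to0$. If $u_n\to v$ in $L^1$ and $\liminf_nE_{\eps_n}(u_n;\Omega)<\infty$, then $v\in\YY(\Omega)$ by Proposition \ref{P}(a). The lower limit is then at least $E_0(v;\Omega)$ by Proposition \ref{P}(b) and Theorem \ref{T1}. Recovery sequences are given by Proposition \ref{P}(d). \qed

\end{document}
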